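\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Randomization by bipermutive cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every one-dimensional bipermutive cellular automaton drives every shift-invariant measure with positive conditional probabilities to the uniform measure, along a set of times of density one. No algebraic structure is required of the rule. If the conditional probabilities are bounded below, the convergence has a polynomial rate and almost every orbit equidistributes. The proof resembles the method of Hochman and Shmerkin, in which the statistics of orbits are read from magnified pieces of the initial measure. For linear rules over $\Fp$ we show that positive entropy and total ergodicity suffice, which gives a version of Host's theorem in positive characteristic.
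\end{abstract}

\section{Introduction}

\subsection{Background}

Let $A$ be an alphabet of $q\ge2$ symbols, let $(\sigma x)_i=x_{i+1}$ be the shift on $A^\Z$, and let $\lambda$ be the uniform Bernoulli measure. A cellular automaton is a map $F:A^\Z\to A^\Z$ of the form
\[
(Fx)_i=f(x_{i+l},\ldots,x_{i+r}).
\]
It is \textbf{bipermutive} if $l<r$ and $f$ is a bijection in its first variable, and also in its last, whenever the other variables are fixed. The simplest example is $x_i+x_{i+1}\bmod 2$, but any Latin square gives a rule of this kind. Such automata preserve $\lambda$, and one expects them to carry any disordered initial state towards $\lambda$. We say that $F$ \textbf{randomizes} a probability measure $\mu$ if $F^n\mu\to\lambda$ weak-* along a set of $n$ of density one. Some times do have to be discarded: in the example above, $F^{2^k}$ adds only two coordinates.

The phenomenon was discovered by Miyamoto \cite{Miy} and Lind \cite{Lind}, for addition modulo 2 and Bernoulli measures. Laws of large numbers were obtained by Cai and Luo \cite{CL}. Ferrari, Maass, Mart\'inez and Ney \cite{FMMN}, and Pivato and Yassawi \cite{PY02,PY06}, treated more general linear rules and measures. Hellouin de Menibus, Salo and Theyssier \cite{HST} determined which endomorphisms of abelian full shifts randomize the harmonically mixing measures. There are also results for rules that reduce to affine ones \cite{HMM}, and for multiplication in nilpotent groups \cite{Piv03}.

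These proofs all come down to following characters of an abelian group under iteration. Whether randomization occurs without such structure is one of the open problems in Pivato's survey \cite{Piv09}, where it is raised both for products in non-abelian groups and for other permutive rules; see also \cite{KT,HST}. For a general bipermutive rule, the known results concern measures that are already invariant \cite{Piv05,KT}. To our knowledge the problem was open even for a Bernoulli measure and the rule $x_ix_{i+1}$ in a non-abelian simple group. Here we solve it for all bipermutive rules.

\subsection{Main results}

Let $X=(X_i)_{i\in\Z}$ have law $\mu$, let $\F_j$ be the $\sigma$-algebra generated by $(X_i)_{i\le j}$, and put
\[
\omega_j=\min_{a\in A}\mu(X_j=a\mid\F_{j-1}).
\]
We call $\mu$ \textbf{positive} if $\omega_j>0$ a.s. for all $j$. For $\alpha>0$, we call it \textbf{$\alpha$-positive} if $\omega_j\ge\alpha$ a.s. for all $j$. Fully supported Bernoulli measures, Markov measures with positive transition probabilities, and Gibbs measures for H\"older potentials on $A^\Z$ are all $\alpha$-positive for some $\alpha$. Write $\|\nu-\lambda\|_K$ for the total variation distance between the marginals of $\nu$ and $\lambda$ on the coordinates $0,\ldots,K-1$.

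\begin{thm}\label{thm:main}
A bipermutive cellular automaton $F$ randomizes every positive shift-invariant measure $\mu$. If $\mu$ is $\alpha$-positive, then for all $K,N\ge1$ and $n_0\ge0$,
\[
\frac1N\sum_{n=n_0}^{n_0+N-1}\|F^n\mu-\lambda\|_K^2\le 4K\log q\cdot\left(\frac KN\right)^{c},
\]
where $c\in(0,1)$ depends only on $\alpha$, $q$ and $r-l$.
\end{thm}

No ergodicity or mixing is assumed. Positivity cannot simply be dropped, since the rule may preserve a smaller alphabet. Nor is permutivity on one side enough, as the product of $\sigma$ with the rule $x_i+x_{i+1}$ shows. In particular, we say nothing about Rule 30.

The rate is strong enough to control individual orbits.

\begin{thm}\label{thm:pointwise}
Let $F$ be bipermutive and let $\mu$ be shift-invariant and $\alpha$-positive. Then $\mu$-a.e. $x$ equidistributes for $\lambda$ under $F$. More precisely, there is $c'=c'(F,\alpha)>0$ such that, for every function $\varphi$ of finitely many coordinates and $\mu$-a.e. $x$,
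\[
\frac1N\sum_{n<N}\varphi(F^nx)=\int\varphi\,d\lambda+O_{\varphi,x}(N^{-c'}).
\]
\end{thm}

This is false without shift invariance. If $l=0$ and $r=1$, one can choose $X_0,X_1,\ldots$ in turn so that the symbols $(F^nX)_0$ are independent with any prescribed biased law of full support, and the resulting measure can be taken $\alpha$-positive. However, only a small proportion of the sites can be biased in this way. Let $\nu_{x,N}=\frac1N\sum_{n<N}\delta_{F^nx}$.

\begin{thm}\label{thm:nonstationary}
Let $F$ be bipermutive with $r>0$, and let $\mu$ be any $\alpha$-positive measure. Then for $\mu$-a.e. $x$ and all $K,W\ge1$,
\[
\limsup_{N\to\infty}\frac1W\sum_{i<W}\|\sigma^i\nu_{x,N}-\lambda\|_K^2\le 4(r+1)^2K\log q\cdot\left(\frac KW\right)^c .
\]
\end{thm}

For linear rules, positivity can be replaced by much softer hypotheses. Recall that $\mu$ is \textbf{totally ergodic} if it is invariant and ergodic under $\sigma^k$ for all $k\ge1$.

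\begin{thm}\label{thm:linear}
Let $p$ be prime, $A=\Fp$, and let $F=\sum_i c_i\sigma^i$ be a finite sum with at least two non-zero coefficients in $\Fp$. If $\mu$ is totally ergodic and has positive entropy, then $F$ randomizes $\mu$, and $\mu$-a.e. $x$ equidistributes for $\lambda$ under $F$.
\end{thm}

Ergodicity alone is not enough. For $j$ modulo $p$, take Haar measure on the group of sequences that vanish off $j+p\Z$, and average over $j$. The result is ergodic, has positive entropy, and is fixed by $(1+\sigma)^p$. Positive entropy, on the other hand, is not necessary \cite{PY06}. The earlier sufficient conditions known to us require decay of Fourier coefficients, or special structure such as a Markov property.

The proof of Theorem \ref{thm:nonstationary} follows the plan that Hochman and Shmerkin \cite{HS} used to find normal numbers in fractals. They showed by a martingale argument that the limit measures of a typical orbit are averages of magnified conditional pieces of the initial measure. The limits therefore inherit small-scale properties of that measure, and it remains to find an inherited property that only one invariant measure can have. In \cite{HS} this property concerns the dimension of convolutions. We have no convolution, and use positivity instead. Theorems \ref{thm:nonstationary} and \ref{thm:linear} use the martingale argument of \cite{HS} as it stands, while Theorems \ref{thm:main} and \ref{thm:pointwise} use a similar decomposition in the mean.

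The second step descends from Rudolph's theorem \cite{Rud}. Host, Maass and Mart\'inez \cite{HMM} and Pivato \cite{Piv05} adapted its entropy argument to automata, to show that certain conditional measures of a jointly invariant measure are uniform on their supports. Our main technical result, Proposition \ref{prop:deficit}, is a finite form of that argument which needs no invariance and loses only a constant factor at each scale. For multiplication on the circle, rigidity was used to study averages of iterates in \cite{JR}, and was made effective in \cite{BLMV}.

\subsection{Applications}

\subsubsection{Iterated products in finite groups}

Given a sequence $g_0,g_1,\ldots$ in a finite group $G$, replace it by $g_0g_1,\,g_1g_2,\ldots$ and repeat. The leading terms are $g_0,\ g_0g_1,\ g_0g_1g_1g_2,\ldots$

\begin{cor}
If the $g_i$ are independent with a common law of full support, then almost surely every word of length $k$ occurs in the sequence of leading terms with frequency $|G|^{-k}$.
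\end{cor}

Indeed, the occurrence of a given word at time $n$ depends on finitely many coordinates of $F^nx$, and under $\lambda$ the leading terms are independent and uniform. So Theorem \ref{thm:pointwise} applies.

\subsubsection{Host's theorem in positive characteristic}

Host \cite{Host} proved that typical points of an ergodic $\times a$-invariant measure of positive entropy are normal in every base coprime to $a$. Replace the circle by $\mathbb{T}_p=\Fp((1/t))/\Fp[t]$. Multiplication by $t$ is the one-sided shift, and multiplication by a polynomial is a linear automaton. Applying Theorem \ref{thm:linear} to the natural extension gives:

\begin{cor}
Let $\mu$ be a measure on $\mathbb{T}_p$ that is totally ergodic and of positive entropy under multiplication by $t$. For $\mu$-a.e. $x$ and every non-zero $P\in\Fp[t]$ that is not a monomial, $(P^nx)$ equidistributes for Haar measure.
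\end{cor}

\subsection{Organization of the paper}

Section \ref{sec:orbits} describes what the iterates of $F$ inherit from $\mu$. Section \ref{sec:entropy} contains preliminaries on entropy, and Section \ref{sec:deficit} the main estimate. Theorems \ref{thm:main}--\ref{thm:nonstationary} are deduced in Section \ref{sec:proofs}. Theorem \ref{thm:linear} is proved in Section \ref{sec:linear}, which does not depend on Sections \ref{sec:entropy}--\ref{sec:proofs}.

\section{Relating orbits to the initial measure}\label{sec:orbits}

Fix a bipermutive $F$ and any probability measure $\mu$ on $A^\Z$. It is convenient to move with the right edge of the neighborhood. Put $D=r-l$ and $X^n=(\sigma^{-r}F)^nX$, so that
\[
X^{n+1}_j=f(X^n_{j-D},\ldots,X^n_j),\qquad (F^nX)_j=X^n_{j+rn}.
\]
For an interval $I$ of integers, write $X^n_I=(X^n_j)_{j\in I}$.

\begin{lem}\label{lem:perm}
Let $n\ge0$, $m\ge1$, $R=mD$ and $j\in\Z$.
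\begin{enumerate}
\item $X^{n+m}_j$ is a function of $X^n_{[j-R,j]}$ that is bijective in the first variable and in the last.
\item The word $X^n_{(j-2R,j]}$ and the pair $\big(X^n_{(j-R,j]},X^{n+m}_{(j-R,j]}\big)$ determine each other.
\end{enumerate}
\end{lem}

\begin{proof}
In $f(X^{n+m-1}_{j-D},\ldots,X^{n+m-1}_j)$, only the first argument depends on $X^n_{j-R}$ and only the last depends on $X^n_j$. So (1) follows by induction on $m$. By (1), the word in (2) determines the pair. Conversely, given $X^n_{(j-R,j]}$, bijectivity in the first variable recovers $X^n_{j-R}$ from $X^{n+m}_j$, then $X^n_{j-R-1}$ from $X^{n+m}_{j-1}$, and so on.
\end{proof}

Thus, once the past is known, what we see at time $n$ is a relabelled piece of $\mu$.

\begin{lem}\label{lem:pieces}
The symbols $X^n_i$ with $i<j$ are $\F_{j-1}$-measurable. Given $\F_{j-1}$, the law of $X^n_j$ is the image of the law of $X_j$ under a permutation of $A$. Hence for every $a\in A$ and every $\sigma$-algebra $\G\subseteq\F_{j-1}$,
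\[
\mu(X^n_j=a\mid\G)\ge\E(\omega_j\mid\G).
\]
\end{lem}

\begin{proof}
The first two statements follow from Lemma \ref{lem:perm}(1). They give $\mu(X^n_j=a\mid\F_{j-1})\ge\omega_j$, and we condition on $\G$.
\end{proof}

The next lemma is the martingale argument of \cite[Theorem 2.1]{HS}, in the form we need.

\begin{lem}\label{lem:martingale}
Let $r,M\ge1$ and $s$ be integers. If the functions $Y_n$ are uniformly bounded and $Y_n$ is $\F_{s+rn}$-measurable, then
\[
\frac1N\sum_{n<N}\big(Y_n-\E(Y_n\mid\F_{s+rn-M})\big)\to0\qquad\mu\text{-a.s.}
\]
\end{lem}

\begin{proof}
If $n-n'\ge M$, then the summand with index $n'$ is $\F_{s+rn-M}$-measurable, and so is orthogonal to the summand with index $n$. The average therefore has second moment $O(1/N)$, and tends to $0$ a.s. along the squares. Boundedness extends this to all $N$.
\end{proof}

\begin{prop}\label{prop:limits}
Suppose that $r>0$ and $\mu$ is $\alpha$-positive. For $\mu$-a.e. $x$, every accumulation point $\nu$ of $(\nu_{x,N})$ is $F$-invariant and $\alpha$-positive.
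\end{prop}

\begin{proof}
Invariance holds because $F$ is continuous. Fix $i<j$, a word $w\in A^{[i,j)}$ and $a\in A$. Let $Y_n$ and $Y_n'$ be the indicators of the events $(F^nX)_{[i,j]}=wa$ and $(F^nX)_{[i,j)}=w$. By Lemma \ref{lem:pieces}, $\E(Y_n\mid\F_{j+rn-1})\ge\alpha Y'_n$. Lemma \ref{lem:martingale} then shows that, almost surely, every accumulation point satisfies $\nu[wa]\ge\alpha\,\nu[w]$. There are countably many choices of $i,j,w,a$, so these inequalities hold simultaneously. Now let $i\to-\infty$ and use martingale convergence.
\end{proof}

\section{Preliminaries on entropy}\label{sec:entropy}

Logarithms are natural. We write $H$ for Shannon entropy, $I$ for mutual information and $\KL$ for relative entropy, and put $\TV(\rho,\rho')=\max_B|\rho(B)-\rho'(B)|$. Besides the chain rules we use Pinsker's inequality, $2\TV^2\le\KL$; see \cite{CT} for these facts. If $\upsilon$ is the uniform law on $A$, then $\log y\le y-1$ gives
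\begin{equation}\label{eq:chi}
\KL(\rho\|\upsilon)=\log q-H(\rho)\le q\sum_{a\in A}\big(\rho(a)-1/q\big)^2 .
\end{equation}

Let $Z,Y,Y^*$ be finite-valued random variables such that $Y^*$ determines $Y$. Let $\rho$ and $\rho^*$ be the conditional laws of $Z$ given $Y$ and given $Y^*$. Then
\begin{equation}\label{eq:refine}
2\,\E\TV(\rho^*,\rho)^2\le\E\KL(\rho^*\|\rho)=H(Z\mid Y)-H(Z\mid Y^*).
\end{equation}

If a law of full support is not uniform, then the probability it assigns to the outcome carries information about the outcome. The following lemma makes this quantitative.

\begin{lem}\label{lem:leak}
Let $Z$ be $A$-valued and let $Y,V$ be finite-valued. Let $\rho$ be the conditional law of $Z$ given $Y$, and put $J=\rho(Z)$. For every real function $J'$ of $V$,
\[
\frac1q\,\E\Big(\min_a\rho(a)\cdot\KL(\rho\|\upsilon)\Big)\le\E(J-J')^2+\frac12I(Z;V\mid Y).
\]
\end{lem}

\begin{proof}
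Put $\bar J=\E(J\mid Y)$. The numbers $\rho(a)$ have arithmetic mean $1/q$, so
\[
\Var(J\mid Y)=\sum_a\rho(a)\big(\rho(a)-\bar J\big)^2\ge\min_a\rho(a)\cdot\sum_a\big(\rho(a)-1/q\big)^2 .
\]
By \eqref{eq:chi}, the left side in the lemma is at most
\[
\E\Var(J\mid Y)=\E\Var(J\mid Y,V)+\E\big(\E(J\mid Y,V)-\bar J\big)^2 .
\]
The first term on the right is at most $\E(J-J')^2$. For the second, let $\tilde\rho$ be the law of $Z$ given $(Y,V)$. Since $0\le\rho(a)\le1$,
\[
\big|\E(J\mid Y,V)-\bar J\big|=\Big|\sum_a(\tilde\rho(a)-\rho(a))\rho(a)\Big|\le\TV(\tilde\rho,\rho).
\]
Now apply \eqref{eq:refine} with $Y^*=(Y,V)$.
\end{proof}

\section{Growth of the entropy deficit}\label{sec:deficit}

For $n,L\ge0$ and $j\in\Z$, define the \textbf{deficit}
\[
d_L(n,j)=\log q-H\big(X^n_j\mid X^n_{[j-L,j)}\big).
\]
It lies in $[0,\log q]$ and is non-decreasing in $L$. A \textbf{square of side $N$} is a set $[n_0,n_0+N)\times[j_0,j_0+N)$ of pairs $(n,j)$ with $n_0\ge0$. Angle brackets denote the average over a given square.

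\begin{prop}\label{prop:deficit}
Let $0<\alpha\le1$ and $\eta\ge0$, and suppose that $\mu(\omega_j<\alpha)\le\eta$ for all $j$. There is $c=c(\alpha,q,D)\in(0,1)$ such that, for every square of side $N$ and every $K\ge1$,
\[
\langle d_K\rangle\le\big(4\eta+8(K/N)^c\big)\log q .
\]
\end{prop}

\subsection{A sketch of the proof}

Suppose that the average deficit is about the same at scale $L$ as at a much larger scale $2R$. Consider one window of length $R$ at two times $R/D$ apart. By Lemma \ref{lem:perm}(2), the two words seen there encode a single word of length $2R$. Since the deficit is nearly constant across these scales, the two words share little information.

For the same reason, a past of length $L$ predicts the next symbol about as well as a past of length $2R$. The automaton only relabels that symbol. So the conditional probability of the symbol that actually occurs is nearly the same at the two times. By positivity and Lemma \ref{lem:leak}, the two words share information in proportion to the deficit.

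These conclusions are compatible only if the deficit is small. All the estimates are linear, so the deficit must in fact grow by a definite factor from scale $L$ to scale $2R$. As it is bounded, it must be very small at small scales.

\subsection{Comparing two scales}

Assume the hypotheses of the proposition and fix a square of side $N$. Let $\kappa=\alpha/(2q)$, so $\kappa\le1/4$, and let $T$ be the least multiple of $D$ with $T\ge4/\kappa$. Put
\[
e_L=\frac{\langle d_L\rangle}{\log q}-4\eta .
\]

\begin{lem}\label{lem:twoscales}
For every $L\ge1$,
\[
e_{2TL}\ge\Big(1+\frac\kappa8\Big)e_L-3\cdot\frac{2TL}N .
\]
\end{lem}

\begin{proof}
Set
\[
R=TL,\qquad m=R/D,\qquad\Delta=\langle d_{2R}\rangle-\langle d_L\rangle,\qquad\e=\frac{2R\log q}N .
\]
Translating the square by $(u,v)$, where $u\ge 0$ and $u+|v|\le2R$, changes the average of any $d_k$ by at most $\e$. For $(n,b)$ in the square, let
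\[
U=X^n_{(b-R,b]},\qquad V=X^{n+m}_{(b-R,b]},\qquad j_k=b-R+1+k .
\]
We estimate $I(U;V)$ from both sides.

\emph{Upper bound.} By Lemma \ref{lem:perm}(2), $I(U;V)=H(U)+H(V)-H(X^n_{(b-2R,b]})$. Expanding each entropy from left to right gives
\[
I(U;V)=\sum_{k<2R}d_k(n,j_k-R)-\sum_{k<R}d_k(n,j_k)-\sum_{k<R}d_k(n+m,j_k).
\]
Average over $(n,b)$. There are $4R$ terms, and the average of each is within $\e$ of the corresponding $\langle d_k\rangle$. By monotonicity in $k$,
\[
\langle I(U;V)\rangle\le2R\langle d_{2R}\rangle-2(R-L)\langle d_L\rangle+4R\e .
\]
Since $2L/R=2/T\le\kappa/2$, this gives
\begin{equation}\label{eq:upper}
\frac{\langle I(U;V)\rangle}R\le2\Delta+\frac\kappa2\langle d_L\rangle+4\e .
\end{equation}

\emph{Lower bound.} Fix $(n,b)$ and $k$ with $L\le k<R$, and write $j=j_k$. Let $Z=X^n_j$ and $Z'=X^{n+m}_j$, and consider the three pasts
\[
Y=X^n_{[j-k,j)},\qquad Y'=X^{n+m}_{[j-L,j)},\qquad Y^*=X^n_{[j-2R,j)} .
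\]
By Lemma \ref{lem:perm}(1), $Y^*$ determines $Y$, $Y'$, and a permutation $\pi$ of $A$ with $Z'=\pi(Z)$. Let $\rho$, $\rho'$ and $\rho^*$ be the laws of $Z$ given $Y$, of $Z'$ given $Y'$, and of $Z$ given $Y^*$. Put
\[
J=\rho(Z),\qquad J'=\rho'(Z'),\qquad J^*=\rho^*(Z).
\]
The law of $Z'$ given $Y^*$ is $\pi\rho^*$. Hence $H(Z'\mid Y^*)=H(Z\mid Y^*)$ and $J^*=(\pi\rho^*)(Z')$. It follows that $|J-J^*|\le\TV(\rho^*,\rho)$ and $|J'-J^*|\le\TV(\pi\rho^*,\rho')$. Applying \eqref{eq:refine} twice,
\begin{align*}
\E(J-J')^2&\le2\,\E(J-J^*)^2+2\,\E(J'-J^*)^2\\
&\le\big(H(Z\mid Y)-H(Z\mid Y^*)\big)+\big(H(Z'\mid Y')-H(Z'\mid Y^*)\big)\\
&\le2d_{2R}(n,j)-d_L(n,j)-d_L(n+m,j).
\end{align*}

Next we use positivity. By Lemma \ref{lem:pieces}, $\min_a\rho(a)\ge\alpha\,\mu(\omega_j\ge\alpha\mid Y)$. By Markov's inequality this is at least $\alpha/2$ outside an event of probability at most $2\eta$. Also $\KL(\rho\|\upsilon)$ is at most $\log q$, and its expectation is $d_k(n,j)\ge d_L(n,j)$. Finally, $J'$ is a function of $V$, because $k\ge L$. So Lemma \ref{lem:leak} gives
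\[
\kappa\big(d_L(n,j)-2\eta\log q\big)\le2d_{2R}(n,j)-d_L(n,j)-d_L(n+m,j)+\tfrac12I(Z;V\mid Y).
\]

The word $Y$ is exactly the part of $U$ to the left of $Z$. By the chain rule, the sum of $I(Z;V\mid Y)$ over $L\le k<R$ is therefore at most $I(U;V)$. Average the last inequality over these $R-L\ge R/2$ values of $k$, and over $(n,b)$. The translations cost at most $(\kappa+4)\e\le5\e$, and we obtain
\begin{equation}\label{eq:lower}
\kappa\big(\langle d_L\rangle-2\eta\log q\big)\le2\Delta+5\e+\frac{\langle I(U;V)\rangle}R .
\end{equation}

Combining \eqref{eq:upper} and \eqref{eq:lower},
\[
\frac\kappa2\big(\langle d_L\rangle-4\eta\log q\big)\le4\Delta+9\e .
\]
Divide by $4\log q$. Since $\Delta/\log q=e_{2TL}-e_L$ and $\e/\log q=2TL/N$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:deficit}}

Let $\theta=(1+\kappa/8)^{-1}$ and define $c\in(0,1)$ by $\theta=(2T)^{-c}$. Since $e_L\le1$ for all $L$, we may assume $K\le N$. Put $L_i=K(2T)^i$, and let $s$ be the largest index with $L_s\le N$. By Lemma \ref{lem:twoscales},
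\[
e_{L_{i-1}}\le\theta\big(e_{L_i}+3L_i/N\big).
\]
Iterate, using $L_i/N\le(2T)^{i-s}$ and $2T\theta\ge2$:
\[
e_K\le\theta^s+3\sum_{i=1}^s\theta^i(2T)^{i-s}=\theta^s\Big(1+3\sum_{i=1}^s(2T\theta)^{i-s}\Big)\le7\theta^s .
\]
As $(2T)^{s+1}>N/K$, we have $\theta^{s+1}<(K/N)^c$. Since $7/\theta<8$, this proves the proposition.\qed

\medskip
Let $v_K(n,j)$ be the total variation distance between the law of $X^n_{[j,j+K)}$ and the uniform law on $A^K$.

\begin{cor}\label{cor:tv}
Under the hypotheses of Proposition \ref{prop:deficit}, on every square of side $N$,
\[
\langle v_K^2\rangle\le K\big(2\eta+4(K/N)^c\big)\log q .
\]
\end{cor}

\begin{proof}
By Pinsker's inequality and the chain rule,
\[
2v_K(n,j)^2\le\sum_{k<K}d_k(n,j+k)\le\sum_{k<K}d_K(n,j+k).
\]
Apply the proposition to $K$ translates of the square.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:pointwise} and \ref{thm:nonstationary}}\label{sec:proofs}

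\subsection{Proof of Theorem \ref{thm:main}}

If $\mu$ is shift-invariant, then so is $F^n\mu$, and $v_K(n,j)=\|F^n\mu-\lambda\|_K$ for all $j$. The quantitative statement is thus Corollary \ref{cor:tv} with $\eta=0$.

Now let $\mu$ be merely positive. All the $\omega_j$ have the same law, so for each $\eta>0$ the hypothesis of Proposition \ref{prop:deficit} holds with some $\alpha>0$. Letting $N\to\infty$ and then $\eta\to0$, we find that $\|F^n\mu-\lambda\|_K^2$ has Ces\`aro limit $0$ for every $K$. The same is then true of the bounded non-negative sequence $\sum_K2^{-K}\|F^n\mu-\lambda\|_K^2$, which therefore tends to $0$ along a set of density one. By shift invariance, $F^n\mu\to\lambda$ along this set.\qed

\subsection{Proof of Theorem \ref{thm:pointwise}}

We may assume that $|\varphi|\le1$, that $\int\varphi\,d\lambda=0$, and that $\varphi$ depends only on the coordinates in $[s,s+K_0)$.

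We claim that $\varphi\circ F^n$ and $\varphi\circ F^{n'}$ are orthogonal in $L^2(\lambda)$ when $n-n'\ge K_0$. Either $r>0$ or $l<0$, and since $\lambda$ is invariant under reflection of the coordinates it is enough to treat $r>0$. By Lemma \ref{lem:pieces} applied to $\lambda$, the word $(F^nX)_{[s,s+K_0)}$ is uniform given $\F_{s+rn-1}$. The function $\varphi\circ F^{n'}$ is measurable for this $\sigma$-algebra, which proves the claim.

It follows that $\Phi_M=\frac1M\sum_{i<M}\varphi\circ F^i$ satisfies $\int|\Phi_M|\,d\lambda\le(2K_0/M)^{1/2}$. This function depends on an interval of at most $K=K_0+(|l|+|r|)M$ coordinates. The average $S_N=\frac1N\sum_{n<N}\varphi\circ F^n$ differs from $\frac1N\sum_{n<N}\Phi_M\circ F^n$ by at most $2M/N$. Hence
\[
\int|S_N|\,d\mu\le\frac{2M}N+\Big(\frac{2K_0}M\Big)^{1/2}+\frac1N\sum_{n<N}\|F^n\mu-\lambda\|_K .
\]
By Theorem \ref{thm:main} and Cauchy--Schwarz, the last term is $O(KN^{-c/2})$. Taking $M=\lceil N^{c/4}\rceil$ gives $\int|S_N|\,d\mu=O(N^{-c/8})$.

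Fix an integer $h>16/c$ and put $N_k=k^h$. Then $\sum_kN_k^{c/16}\int|S_{N_k}|\,d\mu<\infty$, so almost surely $S_{N_k}=O(N_k^{-c/16})=O(1/k)$. For $N_k\le N<N_{k+1}$ we have $|S_N-S_{N_k}|=O(1/k)$. This proves the estimate with $c'=1/h$. Equidistribution follows by applying it to the countably many indicators of cylinders.\qed

\subsection{Proof of Theorem \ref{thm:nonstationary}}

The expression to be bounded is a continuous function of $\nu_{x,N}$. By Proposition \ref{prop:limits}, it is enough to bound it at an $F$-invariant, $\alpha$-positive measure $\nu$. Apply Corollary \ref{cor:tv} to $\nu$, with $\eta=0$ and the square $[0,(r+1)W)^2$. By invariance,
\[
v_K(n,j)=\|\sigma^{j-rn}\nu-\lambda\|_K .
\]
Each $i\in[0,W)$ equals $j-rn$ for at least $W$ points of the square, namely $(n,i+rn)$ with $0\le n<W$. Therefore
\[
\frac1W\sum_{i<W}\|\sigma^i\nu-\lambda\|_K^2\le(r+1)^2\langle v_K^2\rangle\le4(r+1)^2K(K/W)^c\log q,
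\]
as required.\qed

\section{Linear rules: proof of Theorem \ref{thm:linear}}\label{sec:linear}

Let $F$ and $\mu$ be as in the theorem. Reflection of the coordinates preserves the hypotheses, so we may assume that the largest exponent $r$ of $F$ is positive. Write
\[
F=\zeta\,\sigma^r\,u(\sigma^{-1}),\qquad u(z)=1+\gamma z^e+(\text{higher terms})\in\Fp[z],
\]
where $\zeta,\gamma\ne0$ and $e\ge1$. Fix a power $B$ of $p$ with $B>e$. Then $u(z)^{B^k}=u(z^{B^k})$ for all $k\ge0$.

\subsection{Conditional Fourier coefficients}

For $g=\sum_jg_jz^j\in\Fp[z]$ and $M\ge1$, put
\[
\chi_g(x)=\exp\Big(\frac{2\pi i}p\sum_jg_jx_{-j}\Big),\qquad\beta_M(g)=\big|\E(\chi_g\mid\F_{-M})\big| .
\]
The functions $\beta_M(g)$ have the following properties.
\begin{enumerate}
\item[(a)] $\beta_M(g)$ depends only on $g$ modulo $z^M$.
\item[(b)] $\beta_{M+s}(z^sg)=\beta_M(g)\circ\sigma^{-s}$ for $s\ge0$.
\item[(c)] $1-\beta_M(g)^2\le p^2\big(1-\beta_M(\gamma g)^2\big)$.
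\end{enumerate}
The first two are immediate. For (c), note that $1-\beta_M(g)^2$ is half the conditional mean of $|\chi_g(x)-\chi_g(x')|^2$, where $x,x'$ are conditionally independent samples given $\F_{-M}$. Moreover $\chi_g=\chi_{\gamma g}^{\,j}$ for some $1\le j<p$, and $y\mapsto y^j$ is $j$-Lipschitz on the unit circle.

\begin{prop}\label{prop:fourier}
If $g(0)\ne0$, then
\[
\lim_{k\to\infty}\frac1{B^k}\sum_{n<B^k}\E\big(\beta_{B^k}(gu^n)^2\big)=0 .
\]
\end{prop}

The proof reveals the base-$B$ digits of $n$ one at a time, a device familiar from Ar\i kan's work on polarization \cite{Ari}. Total ergodicity plays the part of the spectral hypothesis in \cite{HS}.

\begin{proof}
Choose digits $n_0,n_1,\ldots$ independently and uniformly from $\{0,\ldots,B-1\}$. The symbol $\E$ and all norms continue to refer to $\mu$. Put
\[
g^{(k)}=g\,u^{n_0+n_1B+\cdots+n_{k-1}B^{k-1}},\qquad\G_k=\F_{-B^k},\qquad a_k=\E(\chi_{g^{(k)}}\mid\G_k),\qquad b_k=|a_k|^2 .
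\]
By bounded convergence, it suffices to prove that $\E b_k\to0$ for almost every sequence of digits.

\emph{Step 1: the losses are summable.} For $0\le j<B$, let $\phi_j$ be the character attached to the polynomial $g^{(k)}(u^{jB^k}-1)$. This polynomial is divisible by $z^{B^k}$, so $\phi_j$ is $\G_k$-measurable; also $\phi_0=1$. If $n_k=j$, then $a_{k+1}$ equals
\[
a^{[j]}=\E(a_k\phi_j\mid\G_{k+1}).
\]
In particular $b_{k+1}\le\E(b_k\mid\G_{k+1})$. Set
\[
\Delta_{k,j}=\|a_k\|_2^2-\|a^{[j]}\|_2^2=\|a_k\phi_j-a^{[j]}\|_2^2 .
\]
Then $\sum_k\Delta_{k,n_k}\le1$. The digit $n_k$ is uniform and independent of the numbers $\Delta_{k,j}$, so the mean of $\sum_k(\Delta_{k,0}+\Delta_{k,1})$ over the digits is at most $B$. Fix a sequence of digits for which this sum is finite.

\emph{Step 2: comparison of the digits $0$ and $1$.} Let $S=\sigma^{-e}$ and $\G'=\F_{-(e+1)B^k}$, which contains $\G_{k+1}$. Put $w=(1-|\E(\phi_1\mid\G')|^2)^{1/2}$. Modulo $z^{(e+1)B^k}$, we have $g^{(k)}(u^{B^k}-1)\equiv\gamma z^{eB^k}g^{(k)}$. So (a), (b) and (c) give
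\[
w^2\ge p^{-2}\big(1-b_k\circ S^{B^k}\big).
\]
Both $a^{[0]}$ and $a^{[1]}$ are $\G'$-measurable, and $\|a^{[0]}w\|_2$ is the distance in $L^2$ from $a^{[0]}\phi_1$ to the $\G'$-measurable functions. Hence
\[
\|a^{[0]}w\|_2\le\|a^{[0]}\phi_1-a^{[1]}\|_2\le\Delta_{k,0}^{1/2}+\Delta_{k,1}^{1/2}.
\]
As $w\le1$, it follows that $\|a_kw\|_2\le2\Delta_{k,0}^{1/2}+\Delta_{k,1}^{1/2}$. Thus the numbers
\[
\e_k=\E\big(b_k(1-b_k\circ S^{B^k})\big)\le5p^2(\Delta_{k,0}+\Delta_{k,1})
\]
are summable.

\emph{Step 3: convergence in $L^1$.} For $y,y'\in[0,1]$ we have $|y-y'|\le y(1-y')+y'(1-y)$. This inequality, together with Cauchy--Schwarz and the invariance of $\mu$, gives
\begin{equation}\label{eq:almost}
\|b_k-b_k\circ S^{B^k}\|_1\le2\e_k,\qquad\E\big(b_k(1-b_k)\big)\le\e_k .
\end{equation}
Write $\bar b_k=\E(b_k\mid\G_{k+1})\ge b_{k+1}$. The numbers $\e'_k=\E b_k-\E b_{k+1}=\|\bar b_k-b_{k+1}\|_1$ are summable. By the same elementary inequality,
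\[
\|b_k-\bar b_k\|_1\le2\big(\E b_k-\E\bar b_k^2\big)\le2\big(\E b_k-\E b_{k+1}^2\big)\le2\e'_k+2\e_{k+1}.
\]
So $\sum_k\|b_{k+1}-b_k\|_1<\infty$, and $b_k$ converges in $L^1$ to some $b_\infty$. By \eqref{eq:almost}, $b_\infty$ takes only the values $0$ and $1$.

\emph{Step 4: the limit vanishes.} Consider the $L^1$ contractions $\mathcal{A}_k\psi=\frac1B\sum_{j<B}\psi\circ S^{jB^k}$. By \eqref{eq:almost} and Step 3, the numbers $\eta_k=\|\mathcal{A}_kb_k-b_{k+1}\|_1$ are summable. For $k'>k$, telescoping gives
\[
\|\mathcal{A}_{k'-1}\cdots\mathcal{A}_kb_k-b_{k'}\|_1\le\sum_{i\ge k}\eta_i .
\]
The product $\mathcal{A}_{k'-1}\cdots\mathcal{A}_k$ is the ergodic average of length $B^{k'-k}$ for $S^{B^k}$, and this map is ergodic. Letting $k'\to\infty$, we get $\|\E b_k-b_\infty\|_1\le\sum_{i\ge k}\eta_i$. Letting $k\to\infty$ shows that $b_\infty$ is constant.

Suppose $b_\infty=1$. Since $\E b_k$ is non-increasing, $b_0=1$ a.s., so $\chi_g$ is $\F_{-1}$-measurable. As $g(0)\ne0$, the symbol $X_0$ is then determined by its past, and $\mu$ has zero entropy. This is a contradiction, so $b_\infty=0$.
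\end{proof}

\subsection{Conclusion of the proof}

Every non-trivial character of $\Fp^\Z$ has the form $\psi=\chi_g\circ\sigma^s$ with $g(0)\ne0$ and $s\in\Z$. The function
\[
\psi\circ F^n=\chi_{\zeta^ngu^n}\circ\sigma^{s+rn}
\]
is $\F_{s+rn}$-measurable. For $Q=B^k$,
\begin{equation}\label{eq:cond}
\big|\E(\psi\circ F^n\mid\F_{s+rn-Q})\big|=\beta_Q(\zeta^ngu^n)\circ\sigma^{s+rn}.
\end{equation}
By (a), the function $\beta_Q(\zeta^ngu^n)$ depends only on the residues of $n$ modulo $p-1$ and modulo $Q$. Let $\e(Q)$ be the mean of its expectation over the period $(p-1)Q$. The two moduli are coprime, so Proposition \ref{prop:fourier}, applied to the polynomials $\zeta^ig$, shows that $\e(B^k)\to0$.

Taking expectations in \eqref{eq:cond} gives
\[
\limsup_{N\to\infty}\frac1N\sum_{n<N}\Big|\int\psi\,dF^n\mu\Big|\le\e(Q).
\]
Next, apply the ergodic theorem for $\sigma^{r(p-1)Q}$ on each residue class of $n$ modulo $(p-1)Q$. It shows that the averages of \eqref{eq:cond} converge a.s. to $\e(Q)$. By Lemma \ref{lem:martingale}, for $\mu$-a.e. $x$,
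\[
\limsup_{N\to\infty}\Big|\frac1N\sum_{n<N}\psi(F^nx)\Big|\le\e(Q).
\]
Let $k\to\infty$. There are countably many characters, so the first bound gives randomization and the second gives equidistribution.\qed

\medskip
For $F=1+\sigma$ we have $\zeta=r=e=1$, and the proof uses only the ergodicity of the maps $\sigma^{p^k}$. This follows from the ergodicity of $\sigma^p$. For this rule it therefore suffices that $\mu$ be ergodic, have positive entropy, and not have $e^{2\pi i/p}$ as an eigenvalue. The example after Theorem \ref{thm:linear} shows that the last condition cannot be omitted.

\end{document}
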